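\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\ad}{\mathrm{ad}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The optimal range of slope classicality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal slope condition for classicality in higher Coleman theory in regular weight, for every Shimura variety and every prime at which the group is quasi-split. We prove the slope bound conjectured by Boxer and Pilloni in all $p$-adic weights, and we show that it is attained in every weight. The bound comes from an estimate for traces of Hecke correspondences on one fixed formal model. It makes a Fredholm determinant integral on weight space, and this lets us carry the ordinary classes given by the Steinberg representation from weight zero to all other weights.
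\end{abstract}

\maketitle

\section{Introduction and proof of optimal slope classicality}

Let $(G,\mc{X})$ be any Shimura datum and let $p$ be a prime such that $G_{\Qp}$ is quasi-split. Choose a Borel subgroup $B=TN$ over $\Qp$ and an isomorphism $\mbb{C}\cong\Cp$. Roots, the half sum $\rho$ of the positive roots and the Weyl group $W$ are taken over $\Cp$, and $u\cdot\lambda=u(\lambda+\rho)-\rho$. Write the Hodge--Tate flag variety as $P\backslash G$ with $P\supset B$. Let $M\supset T$ be the Levi subgroup of $P$, and put $\rho'=w_{0,M}\rho$, where $w_{0,M}\in W_M$ is the longest element.\footnote{Automorphic bundles are attached to representations trivial on $Z_s$, the largest $\mbb{Q}$-anisotropic, $\mbb{R}$-split central torus. In weights and in structure groups of torsors, $G$, $M$ and $T$ therefore stand for their quotients by $Z_s$. Roots and flag varieties are unaffected.}

Normalize $v(p)=1$. Let $T^+$ (resp.\ $T^{++}$) be the set of $t\in T(\Qp)$ with $v(\alpha(t))\geq 0$ (resp.\ $>0$) for all positive roots $\alpha$. A \emph{slope} is a homomorphism $\sigma:T(\Qp)\to\mbb{R}$, and $\sigma\geq\sigma'$ means that this inequality holds on $T^+$. A character $\mu:T(\Qp)\to\Cp^\times$ has slope $v\circ\mu$; when $\mu$ is algebraic we call this slope $\mu$ as well. If $T^+$ acts on a $\Cp$-vector space $H$, then $H_\sigma$ is the sum of the generalized eigenspaces for the characters of slope $\sigma$. We write $\chi(H^\bullet)=\sum_i(-1)^i\dim H^i$.

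Fix an integer $e\geq4$, let $K_e\leq G(\Qp)$ be the principal congruence subgroup of level $p^e$, and let $K^p$ be a neat tame level. Let $X$ be a smooth toroidal compactification of the Shimura variety of level $K^pK_e$, viewed as an adic space over $\Cp$. Let $Y\to X$ be the full flag bundle of the automorphic $M$-torsor, and let $D$ denote the boundary in either space. Each $\kappa\in X^*(T)$ gives a line bundle $\mc{L}_\kappa$ on $Y$, and the push-forwards of these line bundles include all irreducible automorphic vector bundles. Throughout, $\mc{F}_\kappa$ means $\mc{L}_\kappa$ or $\mc{L}_\kappa(-D)$; the results hold for either choice.

The Hodge--Tate period map cuts $Y$ into locally closed pieces $Y_w$, $w\in W$ (precise definitions are in \S\ref{s.norm}). Let $\Lambda$ be the closed polydisc of $p$-adic weights $\lambda\in X^*(T)\otimes\Cp$ with $|\lambda|\leq p^{e-3}$. The line bundles interpolate over $\Lambda$ near $Y_w$, and the \emph{overconvergent cohomology of weight $\lambda$} is the cohomology with supports
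\[ H^i_w(\lambda):=H^i_{Y_w}(\mc{F}_{\kappa(w,\lambda)}),\qquad \kappa(w,\lambda):=-w(\lambda+\rho)-\rho'. \]
The monoid $T^+$ acts on it by Hecke operators $U_t$, normalized so that $U_t=\lambda(t)[K_etK_e]$ when $\lambda$ is algebraic.

Suppose now that $\lambda$ is algebraic and dominant, and put $\kappa=\kappa(w,\lambda)$. Every algebraic $\kappa$ with $\kappa+\rho'$ regular has this form. Let $\Xi\ni w$ be a left or right coset of a standard parabolic subgroup of $W$. Then $Y_\Xi=\bigcup_{u\in\Xi}Y_u$ is closed in the open set $Y_{\leq\Xi}$, the union of the $Y_u$ with $u$ below an element of $\Xi$ in the Bruhat order. We obtain maps
\begin{equation}\label{eq.compare}
H^i(Y,\mc{F}_\kappa)\longrightarrow H^i(Y_{\leq\Xi},\mc{F}_\kappa)\longleftarrow H^i_{Y_\Xi}(\mc{F}_\kappa),
\end{equation}
and we let $T^+$ act on all three terms by $\lambda(t)[K_etK_e]$. The left term is classical. The right term is $H^i_w(\lambda)$ if $\Xi=\{w\}$, and it is the overconvergent cohomology of an algebraic vector bundle on $X$ if $\Xi=W_Mw$. The \emph{critical slopes} are
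\[ \langle\lambda+\rho,\alpha^\vee\rangle\,\alpha,\qquad \alpha\textrm{ a simple root with } ws_\alpha\notin\Xi. \]
A slope is \emph{small} if it is not $\geq$ any critical slope. Our main results are the following.

\begin{theorem}[Optimal slope classicality]\label{thm.class}\leavevmode
\begin{enumerate}
\item For every small slope $\sigma$ and every $i$, both maps in \eqref{eq.compare} are isomorphisms on the parts of slope $\sigma$.
\item There are arbitrarily small $K^p$ such that, for all $w,\lambda,\Xi$ as above and every $\sigma$ that is minimal among the critical slopes,
\[ \chi\big(H^\bullet(Y,\mc{F}_\kappa)_\sigma\big)\neq\chi\big(H^\bullet_{Y_\Xi}(\mc{F}_\kappa)_\sigma\big). \]
\end{enumerate}
Thus, in each regular weight, the small slopes form the largest downward closed set of slopes on which classicality holds at all tame levels.
\end{theorem}

\begin{theorem}[The least slope in $p$-adic weight]\label{thm.slopes}
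Let $w\in W$.
\begin{enumerate}
\item For every $\lambda\in\Lambda(\Cp)$, all slopes occurring in $H^\bullet_w(\lambda)$ are $\geq0$.
\item The integer $\chi_w:=\chi(H^\bullet_w(\lambda)_0)$ is the same for all $\lambda$ with $|\lambda|<p^{e-3}$. There are arbitrarily small $K^p$ such that $(-1)^{\ell(w)}\chi_w>0$ for every $w\in W$.
\end{enumerate}
\end{theorem}

Every algebraic weight satisfies $|\lambda|<p^{e-3}$, and so does any given $p$-adic weight once $e$ is large.

For $\omega^k$ on a modular curve the critical slope is $|k-1|$, and Theorem \ref{thm.class}(1) is the theorem of Coleman \cite{Col1,Col2} and Boxer--Pilloni \cite{BP1} that Howe \cite{Howe} deduced from the unitarity of completed cohomology. For Shimura varieties of abelian type, Boxer and Pilloni \cite{BP2} constructed the overconvergent cohomologies; Remark \ref{rem.compare} matches their definitions with ours. They proved the slope bound on interior cohomology, a weaker bound in general, and classicality under a ``strongly small slope'' condition, which can be relaxed to small slope for compact varieties. For Siegel varieties see also \cite{BP3} and \cite[\S4.6]{BCGP}. Theorem \ref{thm.slopes}(1) is the form for $p$-adic weights of their slope conjecture \cite[\S\S1.3, 6.8]{BP2}. In \cite[\S1.3]{BP2} they also express the belief that the small slope condition is optimal, and Theorem \ref{thm.class}(2) confirms this. It applies, for example, to their bound $k_g-g$ for the $U_p$-slope in Siegel weight $(k_1,\dots,k_g)$. Although Theorem \ref{thm.class}(2) concerns algebraic weights, our proof of it uses the slope bound on all of $\Lambda$.

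Both theorems follow from three lemmas. The first takes the place of unitarity in Howe's argument.

\begin{lemma}\label{lem.lattice}
Let $w\in W$ and $\lambda\in\Lambda(\Cp)$. There are a derived $p$-complete complex $R^+$ of $\mc{O}_{\Cp}$-modules with $H^i(R^+)[1/p]=H^i_w(\lambda)$, and an integer $a$, such that for every $t\in T^+$ the operator $p^aU_t$ is induced by an endomorphism of $R^+$ in the derived category.
\end{lemma}

\begin{lemma}\label{lem.family}
Let $w\in W$ and $t\in T^{++}$. There is a bounded complex $C^\bullet$ of projective Banach $\mc{O}(\Lambda)$-modules, with a compact endomorphism $U$, whose specialization at each $\lambda\in\Lambda(\Cp)$ computes $H^\bullet_w(\lambda)$ with its operator $U_t$.
\end{lemma}

\begin{lemma}\label{lem.steinberg}
There are arbitrarily small $K^p$ such that, for every $w\in W$,
\[ (-1)^{\ell(w)}\chi\big(H^\bullet(Y,\mc{F}_{\kappa(w,0)})_0\big)>0, \]
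where $T^+$ acts by the operators $[K_etK_e]$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm.class} and \ref{thm.slopes}, assuming the lemmas]
Fix $t_0\in T^{++}$. By Lemma \ref{lem.family} and Riesz theory, each $H^i_w(\lambda)$ has the following property. For every $h\in\mbb{R}$, it is the direct sum of a finite dimensional space on which all eigenvalues of $U_{t_0}$ have valuation $\leq h$ and a space on which $U_{t_0}-c$ is bijective whenever $v(c)\leq h$. This property passes to kernels, cokernels and extensions. On $T^+$-modules that have it, $H\mapsto H_\sigma$ is an exact functor with finite dimensional values.

\emph{Theorem \ref{thm.slopes}(1).} Let $t\in T^+$ and $|c|>1$. Choose $m$ so that $\epsilon=c^{-m}p^{-a}$ has $|\epsilon|<1$. By Lemma \ref{lem.lattice} applied to $t^m$, the operator $1-c^{-m}U_t^m$ is induced by $1-\epsilon\phi$ for an endomorphism $\phi$ of $R^+$. The cone of $1-\epsilon\phi$ is derived $\epsilon$-complete and vanishes modulo $\epsilon$, so it is zero. Hence $c$ is not an eigenvalue of $U_t$.

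\emph{Theorem \ref{thm.class}(1).} For $u\in W$ we have $\kappa=\kappa(wu^{-1},u\cdot\lambda)$. Comparing normalizations gives
\begin{equation}\label{eq.shift}
H^i_{Y_{wu^{-1}}}(\mc{F}_\kappa)_\sigma=H^i_{wu^{-1}}(u\cdot\lambda)_{\sigma-(\lambda-u\cdot\lambda)},
\end{equation}
and by Theorem \ref{thm.slopes}(1) this vanishes unless $\sigma\geq\lambda-u\cdot\lambda$. Suppose $wu^{-1}\notin\Xi$. Since $w^{-1}\Xi$ is a group, a reduced word for $u$ contains some $s_\alpha$ with $ws_\alpha\notin\Xi$. Then $s_\alpha\leq u$, and since $\lambda+\rho$ is regular dominant,
\begin{equation}\label{eq.bruhat}
\lambda-u\cdot\lambda\ \geq\ \lambda-s_\alpha\cdot\lambda=\langle\lambda+\rho,\alpha^\vee\rangle\alpha .
\end{equation}
If $u\neq s_\alpha$, the difference is a non-empty sum of positive roots, so the two slopes are distinct. Thus for small $\sigma$ the groups \eqref{eq.shift} vanish for all strata outside $Y_\Xi$. The cones of the maps in \eqref{eq.compare} are built from these strata by long exact sequences, which proves the claim.

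\emph{Theorem \ref{thm.slopes}(2).} Apply Lemma \ref{lem.family} to $t_0$ and set
\[ \zeta(q)=\prod_i\det(1-qU\mid C^i)^{(-1)^i}\in 1+q\,\mc{O}(\Lambda)[[q]]. \]
Its value at $\lambda$ is $\prod_{c\neq0}(1-cq)^{m_\lambda(c)}$, where $m_\lambda(c)$ is the Euler characteristic of the generalized $c$-eigenspace in $H^\bullet_w(\lambda)$. By Theorem \ref{thm.slopes}(1), $m_\lambda(c)=0$ for $|c|>1$. So each coefficient of $\zeta$ is bounded by $1$ on the closed polydisc $\Lambda$, and its reduction modulo the maximal ideal of $\mc{O}_{\Cp}$ is therefore constant on the open polydisc $|\lambda|<p^{e-3}$. It follows that the rational function
\[ \prod_{|c|=1}(1-\overline{c}q)^{m_\lambda(c)}\in\overline{\mbb{F}}_p(q) \]
is independent of such $\lambda$, and so is its degree $\sum_{|c|=1}m_\lambda(c)$. A slope $\sigma\geq0$ with $\sigma(t_0)=0$ is zero, because for any $t\in T^+$ we have $t_0^mt^{-1}\in T^+$ for large $m$. Hence this degree is $\chi(H_w^\bullet(\lambda)_0)$. To find its sign, take $\lambda=0$. The slope $0$ is small, so Theorem \ref{thm.class}(1) with $\Xi=\{w\}$ identifies $\chi_w$ with the Euler characteristic in Lemma \ref{lem.steinberg}.

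\emph{Theorem \ref{thm.class}(2).} Take $K^p$ as in Theorem \ref{thm.slopes}(2). The difference of the two Euler characteristics is the sum of the Euler characteristics of \eqref{eq.shift} over the $u$ with $wu^{-1}\notin\Xi$. A non-zero term requires $\sigma\geq\lambda-u\cdot\lambda$. By \eqref{eq.bruhat} and the minimality of $\sigma$, this forces $u=s_\alpha$ and $\sigma=\langle\lambda+\rho,\alpha^\vee\rangle\alpha$. Therefore
\begin{equation}\label{eq.defect}
\chi\big(H^\bullet(Y,\mc{F}_\kappa)_\sigma\big)-\chi\big(H^\bullet_{Y_\Xi}(\mc{F}_\kappa)_\sigma\big)=\sum_\alpha\chi_{ws_\alpha},
\end{equation}
where $\alpha$ runs over the simple roots with $ws_\alpha\notin\Xi$ whose critical slope is $\sigma$. The sum is non-empty, and each term is non-zero of sign $(-1)^{\ell(w)+1}$.

Finally, a downward closed set containing a slope that is not small contains a minimal critical slope. This gives the last assertion of Theorem \ref{thm.class}.
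\end{proof}

The next section sets up the objects used above and proves the lemmas. In Lemma \ref{lem.lattice} we measure the divisibility of a trace map using differentials and Grothendieck duality. This idea comes from Fakhruddin--Pilloni \cite{FP} and Boxer--Pilloni \cite{BP3}, who work with moduli-theoretic integral models. We use an arbitrary model, which costs only a constant independent of $t$; the norms on differentials that appear are special cases of Temkin's \cite{Tem}. Lemma \ref{lem.family} follows the method of \cite{BP2}. Counting ordinary forms by reducing a Fredholm series is familiar from the eigencurve \cite{CM}, and the fact that Steinberg forms of weight zero are ordinary is a standard tool in automorphy lifting (see e.g.\ \cite{Ger}).

\section{Normalizations and proofs of the lemmas}\label{s.norm}

\subsection{Choices}\label{ss.choices}
Fix a Chevalley model of $(G,B,T)$ over $\mc{O}_{\Cp}$ and integral representatives for $W$. Let $\overline{B}=T\overline{N}$ be the opposite Borel subgroup. We define $K_e$ as the group of $g\in G(\Qp)$ that are integral and congruent to $1$ modulo $p^e$ in this model. It is compact open, and it is the product of its intersections with $N$, $T$ and $\overline{N}$. Let $U_P$ be the unipotent radical of $P$ and $\mf{u}$ its Lie algebra. We use the following known facts.

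\begin{enumerate}
\item[(A)] (See \cite{Har1,Har2} and \cite[\S4]{BP2}.) The smooth projective toroidal compactifications with simple normal crossings boundary form a cofinal system, defined over $\overline{\mbb{Q}}$. They carry left $M$-torsors $\mc{M}$, compatible with change of level, change of cone decomposition and Hecke translation. The bundle attached to $\mf{u}^\vee$ is Hecke equivariantly isomorphic to $\Omega^1_X(\log D)$. For a transition map $f:X'\to X$, the higher direct images of $\mc{O}$ and $\mc{O}(-D')$ vanish. If $f$ is generically Galois and the group acts on $X'$, the invariants in their direct images are $\mc{O}$ and $\mc{O}(-D)$.
\item[(B)] (See \cite{Sch,CS}; for general data, \cite[\S4.4]{BP2} and \cite[\S4]{RC}, which rest on \cite{DLLZ}.) The limit $X_\infty$ over levels at $p$ and cone decompositions has a $G(\Qp)$-equivariant map of diamonds to $P\backslash G$, which is already defined on the limit with a fixed cone decomposition. After trivializing $\mbb{Z}_p(1)$, the pull-back of the $M$-torsor $U_P\backslash G$ is equivariantly isomorphic to the pull-back of $\mc{M}$.
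\end{enumerate}

Put $Y=(B\cap M)\backslash\mc{M}$ and $\mc{T}=(N\cap M)\backslash\mc{M}$, a $T$-torsor over $Y$. By (B) there is an equivariant map $Y_\infty\to\mc{B}:=B\backslash G$, along which $N\backslash G$ pulls back to $\mc{T}_\infty$. For a fixed cone decomposition, $|Y|$ is the quotient of the infinite level space by $K_e$. So a $K_e$-stable quasi-compact open subset of $\mc{B}$ determines one of $Y$, and likewise for $N\backslash G$ and $\mc{T}$.

For $\kappa\in X^*(T)$, let $\mc{L}_\kappa$ be the sheaf of functions on $\mc{T}$ with $f(hz)=\kappa(h)f(z)$ for $h\in T$. The group $G(\Qp)$ acts in the tower by $(gf)(z)=f(zg)$. By (A), the pull-back of $\Omega^1_X(\log D)$ to $Y$ is filtered by the $\mc{L}_{-\gamma}$ for the roots $\gamma$ in $\mf{u}$. The bundle $\Omega^1_{Y/X}$ is filtered by the $\mc{L}_{-\gamma}$ for the negative roots $\gamma$ of $M$. Together these $\gamma$ form a positive system $\Psi$ with half sum $\rho'$. Thus there is a Hecke equivariant filtration with
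\begin{equation}\label{eq.filtration}
\mathrm{gr}\,\Omega^1_Y(\log D)=\bigoplus_{\gamma\in\Psi}\mc{L}_{-\gamma}.
\end{equation}
For $w\in W$ we put
\begin{equation}\label{eq.delta}
\delta_w:=\sum_{\gamma\in\Psi,\ w^{-1}\gamma>0}w^{-1}\gamma=\rho+w^{-1}\rho',\qquad\textrm{so that}\qquad w^{-1}\kappa(w,\lambda)+\delta_w=-\lambda.
\end{equation}

\subsection{Strata and $p$-adic weights}\label{ss.strata}
Let $S_w\subset\mc{B}$ be the set of points specializing into the cell $B\backslash Bw\overline{B}$ of the special fibre. It is $K_e$-stable, and $Y_w$ is the corresponding subset of $Y$. The set $S_{\leq w}=\bigcup_{u\leq w}S_u$ is quasi-compact and open.

A point of the chart $B\backslash B\overline{N}w$ is uniquely $x=Bwx_+x_-$ with $x_+\in w^{-1}\overline{N}w\cap N$ and $x_-\in w^{-1}\overline{N}w\cap\overline{N}$. Writing $x_\pm$ as products in root groups gives coordinates $x_\alpha$, indexed by the roots with $w\alpha<0$. In these coordinates
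\[ S_w=\{|x_\alpha|<1\textrm{ for }\alpha>0,\ |x_\alpha|\leq1\textrm{ for }\alpha<0\},\qquad x_\alpha(xt)=\alpha(t)^{-1}x_\alpha(x). \]
Here, as usual for adic spaces, strict inequalities are closed conditions.

We claim that $S_wt\subset S_{\leq w}$ for $t\in T^+$. Indeed, $xt=Bw(t^{-1}x_+t)(t^{-1}x_-t)$. The point $Bw(t^{-1}x_+t)$ specializes into the closure of $B\backslash BwB$, which meets $B\backslash Bu\overline{B}$ only for $u\leq w$. The last factor is an integral point of $\overline{N}$, so it preserves every $S_u$. This proves the claim, and so each $S_{\leq w}$ is stable under $T^+$.

Let $\mbb{D}_R$ be the polydisc $\{|x_\alpha|\leq R\}$ in the chart. A point of $N\backslash G$ above $x$ is uniquely $z=Nw\,\tau(z)\,x_+x_-$ with $\tau(z)\in T$. If $R>1$ is close enough to $1$, then for $x\in\mbb{D}_R$ and $k\in K_e$,
\begin{equation}\label{eq.cong}
x_\alpha(xk)\equiv x_\alpha(x)\quad\textrm{and}\quad\tau(zk)\tau(z)^{-1}\equiv1\pmod{p^{e-1}}.
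\end{equation}
To see this, conjugate $k$ past $x_+x_-$ and decompose the result in $w^{-1}NT\overline{N}w$. For $R=1$ this gives the congruences modulo $p^e$, and in general one loses a bounded power of $R$.

Let $V_R\subset Y$ correspond to $\mbb{D}_R$, and let $\mbb{T}\subset T$ be the affinoid subgroup of elements congruent to $1$ modulo $p^{e-1}$. By \eqref{eq.cong}, the condition $\tau\in\mbb{T}$ defines a quasi-compact open subset $\mc{T}^\circ\subset\mc{T}|_{V_R}$. It is smooth over $V_R$ and each geometric fibre is one $\mbb{T}$-orbit, so it is an \'etale $\mbb{T}$-torsor. For $|\kappa|\leq p^{e-3}$, the formula $h^\kappa=\exp\langle\kappa,\log h\rangle$ defines an analytic character of $\mbb{T}$ of absolute value $1$. We let $\mc{L}_\kappa$ be the sheaf of functions on $\mc{T}^\circ$ with $f(hz)=h^\kappa f(z)$. By \'etale descent it is a line bundle on $V_R$, and for algebraic $\kappa$ it is the restriction of the bundle defined before. Since $|f|$ is constant on the fibres of $\mc{T}^\circ$, the bundle $\mc{L}_\kappa$ has a natural metric. The norm of a generator over a quasi-compact open set is bounded above and away from zero.

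For $t\in T^+$, define an automorphism of $\mc{T}_\infty$ by
\[ z\tilde t:=(wt^{-1}w^{-1})\,z\,t. \]
It lifts the action of $t$ on $Y_\infty$ and it preserves $\tau$. It therefore gives an \emph{isometry} $\tilde t:t^*\mc{L}_\kappa\to\mc{L}_\kappa$ over $\mbb{D}_R\cap\mbb{D}_Rt^{-1}$. For algebraic $\kappa$, the natural action of $t$ is
\begin{equation}\label{eq.twist}
t=(w^{-1}\kappa)(t)\,\tilde t.
\end{equation}

\subsection{The operators $U_t$}\label{ss.U}
Let $S=O\setminus O'$, where $O'\subset O\subset\mc{B}$ are quasi-compact open sets stable under $K_e$ and $T^+$. Write $\mbb{H}_S$ for the colimit, over levels at $p$ and cone decompositions, of the cohomology of $\mc{F}_\kappa$ with supports in the subset corresponding to $S$. By (A), $\mbb{H}_S^{K_e}$ is this cohomology on $Y$. For $g$ in the monoid generated by $K_e$ and $T^+$, the set $S\cap Sg^{-1}$ is open in $Sg^{-1}$ and closed in $S$. Pull-back, restriction and extension of supports then give
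\[ \mbb{H}_S\to\mbb{H}_{Sg^{-1}}\to\mbb{H}_{S\cap Sg^{-1}}\to\mbb{H}_S. \]
This is an action of the monoid, because $x\in S$ and $xgg'\in S$ imply $xg\in S$. It is compatible with the long exact sequences for supports, and it needs an identification $g^*\mc{F}_\kappa\cong\mc{F}_\kappa$ only near $S\cap Sg^{-1}$. So for $S=S_w$ and $\kappa=\kappa(w,\lambda)$ with $\lambda\in\Lambda(\Cp)$, we get in the same way an action of the monoid generated by $K_e$ and the $\tilde t$. On $H^\bullet_w(\lambda)$ we define
\[ U_t:=\delta_w(t)^{-1}\sum_{k\in K_e/(K_e\cap tK_et^{-1})}k\,\tilde t. \]
The coset representatives can be taken in $K_e\cap N(\Qp)$, which shows $U_{tt'}=U_tU_{t'}$. For algebraic $\lambda$, \eqref{eq.delta} and \eqref{eq.twist} give $U_t=\lambda(t)[K_etK_e]$.

We will use the following description at finite level. Let $Z$ be the flag bundle over a smooth toroidal compactification of level $K^p(K_e\cap tK_et^{-1})$, chosen so that the projection and translation by $t$ give morphisms $p_1,p_2:Z\to Y$. Put $Z_j=p_j^{-1}(Y_w)$. Then $\delta_w(t)U_t$ is the composite
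\begin{equation}\label{eq.corr}
R\Gamma_{Y_w}(\mc{F}_\kappa)\xrightarrow{p_2^*}R\Gamma_{Z_1\cap Z_2}(p_2^*\mc{F}_\kappa)\xrightarrow{\tilde t}R\Gamma_{Z_1}(\mc{F}_{\kappa,Z})\xrightarrow{\mathrm{tr}}R\Gamma_{Y_w}(\mc{F}_\kappa),
\end{equation}
where $\mc{F}_{\kappa,Z}$ is $p_1^*\mc{L}_\kappa$ or $p_1^*\mc{L}_\kappa(-D_Z)$. Let $\omega_Y$ and $\omega_Z$ be the canonical bundles. The trace is the natural inclusion $\mc{F}_{\kappa,Z}\to p_1^*(\mc{F}_\kappa\otimes\omega_Y^{-1})\otimes\omega_Z$ followed by the duality trace $Rp_{1*}\omega_Z\to\omega_Y$. Indeed, by (A) both are maps of sheaves $p_{1*}\mc{F}_{\kappa,Z}\to\mc{F}_\kappa$, and they agree away from $D$.

\subsection{Proof of Lemma \ref{lem.lattice}}
\begin{proof}
Put $n=\dim Y$, $V=V_1$ and $V'=V\setminus Y_w$; both $V$ and $V'$ are quasi-compact open. All integers $a_i$ and all constants implied by $\ll$ below are independent of $t$.

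\emph{Step 1: a model of $Y$.} Start with a flat projective model $\ms{Y}$ of $Y$ over the integers $\mc{O}_F$ of a finite extension $F/\Qp$, and let $\mf{Y}$ be the $p$-adic completion of $\ms{Y}_{\mc{O}_{\Cp}}$. After an admissible blow-up \cite{BL}, we may assume the following:
\begin{itemize}
\item $V$ and $V'$ are the generic fibres of open subsets $\mf{V}\supset\mf{V}'$ of $\mf{Y}$;
\item $\mc{L}_\kappa$ extends to a line bundle $\mf{L}$ on $\mf{V}$;
\item $\Omega^n_Y(\log D)$ extends to a line bundle $\ms{K}$ on $\ms{Y}$, and $\mc{O}(-D)$ extends to an invertible ideal $\ms{I}$.
\end{itemize}
An admissible ideal is finitely generated and contains a power of $p$, so the blow-up is defined over $\mc{O}_F$ after enlarging $F$. Let $\mf{F}$ be $\mf{L}$ or $\mf{L}\otimes\ms{I}$, according to the choice of $\mc{F}_\kappa$. With $\mf{S}=\mf{V}\setminus\mf{V}'$, set
\[ R^+=R\Gamma_{\mf{S}}(\mf{V},\mf{F}). \]
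A finite affine \v{C}ech cover shows that $R^+$ is derived $p$-complete and that $R^+[1/p]=R\Gamma_{Y_w}(\mc{F}_\kappa)$.

Let $\omega^\bullet_{\ms{Y}}$ be the relative dualizing complex over $\mc{O}_F$, shifted so that its generic fibre is $\omega_Y$ in degree zero. Morphisms of bounded coherent complexes commute with inverting $p$, so there is a map $\omega^\bullet_{\ms{Y}}\to\ms{K}\otimes\ms{I}$ equal to $p^{a_1}$ on the generic fibre. These data are now fixed. When $F$ is enlarged below, we use their base changes.

\emph{Step 2: a model of $Z$.} Given $t$, choose a normal flat projective model $\ms{Z}$ of $Z$ to which $p_1$ and $p_2$ extend. By the reduced fibre theorem \cite{BLR}, after enlarging $F$ and normalizing we may assume that its special fibre is geometrically reduced, with geometrically irreducible components. Let $\mf{Z}$ be the completion of $\ms{Z}_{\mc{O}_{\Cp}}$, and put $\mf{V}_{12}=p_1^{-1}\mf{V}\cap p_2^{-1}\mf{V}$.

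The complex $\omega^\bullet_{\ms{Z}}$ lies in degrees $\geq0$. Its zeroth cohomology sheaf $\omega_{\ms{Z}}$ is reflexive and equals $\Omega^n_{\ms{Z}/\mc{O}_F}$ on the smooth locus. Duality gives
\begin{equation}\label{eq.trace}
Rp_{1*}\omega_{\ms{Z}}\to Rp_{1*}\omega^\bullet_{\ms{Z}}\to\omega^\bullet_{\ms{Y}}\to\ms{K}\otimes\ms{I},
\end{equation}
which is $p^{a_1}$ times the trace on the generic fibre. By flat base change and formal functions, \eqref{eq.trace} induces the corresponding map for $\mf{Z}\to\mf{Y}$.

The metric defined by $\mf{L}$ and the natural metric on $\mc{L}_\kappa$ differ by a bounded factor on $V$, and $\tilde t$ is an isometry for the natural metric. Since $\mf{Z}$ has reduced special fibre, functions bounded by $1$ on the generic fibre of an open subset of $\mf{Z}$ are integral. So for some $a_2$ we obtain
\begin{equation}\label{eq.L}
p^{a_2}\tilde t:p_2^*\mf{L}\to p_1^*\mf{L}\quad\textrm{on }\mf{V}_{12}.
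\end{equation}

\emph{Step 3: the Jacobian.} We claim that there is $a_3$ such that, for $j=1,2$, the natural map on generic fibres, multiplied by $p^{a_3}\delta_w(t)^{-1}$, extends to
\begin{equation}\label{eq.jac}
p_1^*\ms{K}\otimes p_j^*\ms{I}\to\omega_{\ms{Z}}\quad\textrm{on }\mf{V}_{12}.
\end{equation}
We may assume $\delta_w(t)\in F$. The map is algebraic, and it is regular on $Z$ because $p_j^*D\geq D_Z$. As $\omega_{\ms{Z}}$ is reflexive, it suffices to check the claim at each generic point $\xi$ of the special fibre that lies in $\mf{V}_{12}$. The model is smooth at $\xi$. Let $z\in Z$ be the rank one point specializing to $\xi$, and let $\|\cdot\|$ be the norm on differential forms at $z$ given by the lattice $\Omega^\bullet_{\ms{Z}/\mc{O}_F,\xi}$. Since $\ms{I}\subset\mc{O}$, it is enough to show
\begin{equation}\label{eq.est}
\|p_1^*\eta\|\ll|\delta_w(t)|
\end{equation}
for a local generator $\eta$ of $\ms{K}$, with a constant independent of $\ms{Z}$ and $\xi$.

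Fix, independently of $t$, a finite affinoid cover of $V$ such that on each member $\Omega^1_Y(\log D)$ has two bases. The first has the form $d\log f_1,\dots,d\log f_n$ with $f_i$ rational functions. The second, $(\eta_\gamma)_{\gamma\in\Psi}$, is adapted to the filtration \eqref{eq.filtration}. At $\xi$, every non-zero rational function on $Z_{\Cp}$ is a constant times a unit. Hence $\|p_j^*d\log f_i\|\leq1$. The finitely many change of basis matrices are bounded, so
\[ \|p_1^*\eta_\gamma\|\ll1\quad\textrm{and}\quad\|p_2^*\eta'_\gamma\|\ll1, \]
where $(\eta_\gamma)$ and $(\eta'_\gamma)$ are the adapted bases on members of the cover containing $p_1(z)$ and $p_2(z)$. The filtration is Hecke equivariant, so
\[ p_2^*\eta'_\gamma=c_\gamma\,p_1^*\eta_\gamma+(\textrm{terms in earlier steps of the filtration}). \]
Applying \eqref{eq.twist} to $\mc{L}_{-\gamma}$, on which $\tilde t$ is an isometry, gives $|c_\gamma(z)|^{-1}\ll|(w^{-1}\gamma)(t)|$.

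Now take the wedge product of the forms $p_2^*\eta'_\gamma$ for $w^{-1}\gamma>0$ and the forms $p_1^*\eta_\gamma$ for $w^{-1}\gamma<0$. It has norm $\ll1$, and by triangularity it equals
\[ \pm\Big(\prod_{w^{-1}\gamma>0}c_\gamma\Big)\,p_1^*\bigwedge_{\gamma\in\Psi}\eta_\gamma. \]
The form $\bigwedge\eta_\gamma$ differs from a generator of $\ms{K}$ by a factor that is bounded above and below. In view of \eqref{eq.delta}, this proves \eqref{eq.est}.

\emph{Step 4: the endomorphism.} Put $\mf{G}=p_1^*(\mf{F}\otimes\ms{K}^{-1}\otimes\ms{I}^{-1})\otimes\omega_{\ms{Z}}$. The maps \eqref{eq.L} and \eqref{eq.jac} combine to a map $p_2^*\mf{F}\to\mf{G}$ on $\mf{V}_{12}$; here we take $j=1$ if $\mf{F}=\mf{L}$ and $j=2$ if $\mf{F}=\mf{L}\otimes\ms{I}$. Let $\mf{S}_j=p_j^{-1}\mf{S}$. The specialization map $Z\to\mf{Z}$ is a closed surjection, and the preimage of $\mf{S}_j$ is $Z_j$. Hence $\mf{S}_1\cap\mf{S}_2$ is open in $\mf{S}_2$ and closed in $\mf{S}_1$. Using \eqref{eq.trace} for the last arrow, we can form
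\[ R^+\to R\Gamma_{\mf{S}_1\cap\mf{S}_2}(p_2^*\mf{F})\to R\Gamma_{\mf{S}_1}(\mf{G})\to R^+. \]
By \eqref{eq.corr}, this induces $p^{a_1+a_2+a_3}U_t$ after inverting $p$.
\end{proof}

\subsection{Proof of Lemma \ref{lem.family}}
\begin{proof}
Applying \S\ref{ss.strata} to the universal character gives a line bundle on $V_R\times\Lambda$, and \eqref{eq.corr} makes sense over $\Lambda$. Since $t\in T^{++}$, we can choose $R\in p^{\mbb{Q}}$ with $1<R<p$ such that \eqref{eq.cong} holds and $R\leq|\alpha(t)|^{-1}$ for all $\alpha>0$. The set
\[ S'=\{|x_\alpha|<R^{-1}\textrm{ for }\alpha>0,\ |x_\alpha|\leq R\textrm{ for }\alpha<0\} \]
is $K_e$-stable by \eqref{eq.cong}; let $Y'\subset V_R$ correspond to it. The intersection $S'\cap S_wt^{-1}$ is open in $S_wt^{-1}$ and closed in $S'$. Therefore $U_t$ factors as
\[ R\Gamma_{Y_w}\xrightarrow{\ \phi\ }R\Gamma_{Y'}\xrightarrow{\mathrm{res}}R\Gamma_{Y_w}, \]
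where $\phi$ is defined as in \eqref{eq.corr}, and $\mathrm{res}$ is restriction from the pair $(V_R,V_R\setminus Y')$ to the pair $(V_1,V_1\setminus Y_w)$.

Each complex that occurs here or in \eqref{eq.corr} is the relative cohomology of a pair of quasi-compact open sets. Represent it by the shifted cone of a map of alternating \v{C}ech complexes, using finite affinoid covers in $Y$ or $Z$ and their products with $\Lambda$. For the trace, use also the \v{C}ech complexes of the coherent sheaf $p_{1*}\mc{F}_{\kappa,Z}$. The terms are direct summands of modules $E\widehat{\otimes}\mc{O}(\Lambda)$ with $E$ a Banach space of countable type. So they are projective, and their formation commutes with specialization in $\lambda$.

The map $\phi$ is a composite of continuous chain maps and inverses of continuous quasi-isomorphisms, the latter coming from refinement and excision. A bounded acyclic complex of projective Banach modules is contractible, by the open mapping theorem. These quasi-isomorphisms are thus homotopy equivalences, and $\phi$ is represented by a continuous chain map, compatibly with specialization.

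Finally, the closure of $\mbb{D}_1$ lies in $\mbb{D}_R$, and the closure of $\mbb{D}_1\setminus S_w$ lies in $\mbb{D}_R\setminus S'$. The same then holds for the corresponding subsets of $Y$. Since $Y$ is proper, we can choose the covers so that each affinoid for the smaller pair is relatively compact in an affinoid for the larger pair. Then $\mathrm{res}$ is compact in each degree, and we take $U=\mathrm{res}\circ\phi$.
\end{proof}

\subsection{Proof of Lemma \ref{lem.steinberg} and concluding remarks}
\begin{proof}
We shrink the level at an auxiliary prime $l\neq p$. We will show that the slope zero part grows linearly with the index in degree $\ell(w)$, while the cohomology in all other degrees grows more slowly.

\emph{Step 1: the bundle.} Let $d=\dim X$. Write $w=uw'$ with $u\in W_M$ and $w'$ of minimal length in $W_Mw$, and put $j=\ell(w')$, so that $\ell(w)=\ell(u)+j$. The Borel--Weil--Bott theorem for $Y\to X$ gives
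\[ H^i(Y,\mc{L}_{\kappa(w,0)})=H^{i-\ell(u)}(X,\mc{V}), \]
and likewise after twisting by $\mc{O}(-D)$. Here $\mc{V}$ is attached to the irreducible representation of $M$ of lowest weight $\kappa(w',0)=(\rho-w'\rho)-(\rho+\rho')$. By Kostant's theorem, $\rho-w'\rho$ is the lowest weight of a summand of $\bigwedge^j\mf{u}$, and $\rho+\rho'$ is the weight of $\det\mf{u}$. So $\mc{V}$ is a summand of $\Omega^{d-j}_X(\log D)$. Deligne's degeneration of the logarithmic Hodge spectral sequence now gives
\begin{equation}\label{eq.hodge}
\dim H^i(Y,\mc{L}_{\kappa(w,0)})\leq b_{d+i-\ell(w)},\qquad\dim H^i(Y,\mc{L}_{\kappa(w,0)}(-D))\leq b_{d-i+\ell(w)},
\end{equation}
where the $b_r$ are the Betti numbers of the open Shimura variety. The second inequality also uses Serre duality.

\emph{Step 2: the tower.} Put $G'=G^{\ad}$. Let $J_0\supset J_1\supset\cdots$ be compact open subgroups of $G'(\mbb{Q}_l)$, normal in $J_0$ and with trivial intersection, and put $I_m=[J_0:J_m]$. Choose any compact open $K_l\subset G(\mbb{Q}_l)$ with $\ad(K_l)\subset J_0$. We consider the tame levels
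\[ K^p_m=K^{p,l}\cdot\big(K_l\cap\ad^{-1}(J_m)\big), \]
where $K^{p,l}$ is a sufficiently small neat group, independent of $m$. The Shimura varieties of level $K^p_mK_e$ are Galois covers of the one for $m=0$, of degree at most $I_m$. Over each connected component, their components correspond to a chain of normal subgroups of the fundamental group with trivial intersection. By L\"uck's theorem \cite{Luck}, the Betti numbers in such a chain, divided by the index, converge to the $L^2$-Betti numbers. For these locally symmetric spaces the $L^2$-Betti numbers vanish outside the middle degree $d$ \cite{Borel,CG}. Hence \eqref{eq.hodge} gives, at level $K^p_m$,
\begin{equation}\label{eq.small}
\dim H^i(Y,\mc{F}_{\kappa(w,0)})=o(I_m)\qquad\textrm{for }i\neq\ell(w).
\end{equation}

\emph{Step 3: Steinberg forms.} Let $\mc{H}_m$ be the space of harmonic cuspidal $\mc{V}$-valued $(0,j)$-forms of tame level $K^p_m$ and arbitrary level at $p$. By \cite[\S\S2--3]{Har2}, $\mc{H}_m^{K_e}$ injects Hecke equivariantly into both $H^j(X,\mc{V}(-D))$ and $H^j(X,\mc{V})$. The bundle $\mc{V}$ is also defined for the adjoint datum. By \cite[Theorem 3.4]{Har2}, there is a discrete series representation $\pi_\infty$ of $G'(\mbb{R})$ such that every cuspidal representation $\pi_\infty\otimes\pi_f$ of $G'$ contributes a copy of $\pi_f$ to the corresponding space of harmonic forms.

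Let $\mathrm{St}$ be the Steinberg representation of $G'(\Qp)$; it is square-integrable. We apply Clozel's limit multiplicity theorem \cite[Theorems 1A and 1B]{Clo} to the semisimple group $G'$. It provides a compact open $J\subset G'(\mbb{A}_f^{p,l})$ and an $\epsilon>0$ such that $\pi_\infty\otimes\mathrm{St}$ occurs in
\[ L^2_{\mathrm{cusp}}\big(G'(\mbb{Q})\backslash G'(\mbb{A})/JJ_m\big) \]
with multiplicity at least $\epsilon I_m$ for all large $m$. After shrinking $J$ and $\epsilon$, this holds for all $w$ at once.

We transfer these forms to $G$. The subgroup $\ad\,G(\mbb{A}_f)$ is normal in $G'(\mbb{A}_f)$, and $\ad\,G(\mbb{A}_f)\cdot J$ is open. So the set
\[ G'(\mbb{Q})^+\backslash G'(\mbb{A}_f)/\ad\,G(\mbb{A}_f)\cdot J \]
is finite. By weak approximation for the adjoint group $G'$, it has representatives $g_1,\dots,g_r$ that are trivial at $p$ and $l$. Take $K^{p,l}$ so small that $g_i^{-1}\ad(K^{p,l})g_i\subset J$ for all $i$. The $r$ maps $x\mapsto\ad(x)g_i$, from the Shimura tower for $G$ of tame level $K^p_m$ to the tower for $G'$ of tame level $JJ_m$, are $G(\Qp)$-equivariant and jointly surjective. Pull-back therefore embeds a direct sum of at least $\epsilon I_m$ copies of the Steinberg representation of $G(\Qp)$ in $\mc{H}_m^{\oplus r}$.

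The unnormalized Jacquet module of $\mathrm{St}$ is the modulus character, whose value at $t\in T^+$ is $[K_e:K_e\cap tK_et^{-1}]^{-1}$. By Jacquet's lemma, $\mathrm{St}^{K_e}$ surjects onto this module. Thus $\mathrm{St}^{K_e}$ has a one-dimensional quotient on which every $[K_etK_e]$ acts by $1$, and so $(\mathrm{St}^{K_e})_0\neq0$. We conclude that, for large $m$,
\[ \dim H^{\ell(w)}(Y,\mc{F}_{\kappa(w,0)})_0\geq\epsilon I_m/r. \]
Together with \eqref{eq.small}, this proves the inequality of the lemma at level $K^p_m$, for all $w$ and all large $m$. The groups $K^{p,l}$ and $K_l$ could be taken arbitrarily small.
\end{proof}

\begin{remark}\label{rem.compare}
The references \cite{BP2,Howe} use other levels and other supports, but the finite slope part does not depend on these choices. Fix $t\in T^{++}$.

Let $K'\subset K$ be two levels at $p$ for which the operators are defined, with Iwahori factorizations and the same torus part, and let $e_K,e_{K'}$ be the averaging projectors. For large $m$, the maps $e_K\tilde t^m:\mbb{H}_S^{K'}\to\mbb{H}_S^K$ and $e_{K'}\tilde t^m:\mbb{H}_S^K\to\mbb{H}_S^{K'}$ are $T^+$-equivariant, and both composites are non-zero multiples of $U_t^{2m}$. So the two levels give the same finite slope part.

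Next let $S$ be any support as in \S\ref{ss.U} that is a bounded neighborhood of the origin of the chart at $w$. Take $r>0$ small and the level deep. Remove from $S$ first the closed set $\{\max_{\alpha<0}|x_\alpha|>r\}$ and then the open set $\{\max_{\alpha>0}|x_\alpha|\geq r\}$. Each removed piece is disjoint from its translate by $t^m$ for large $m$, so $U_t$ is nilpotent on its cohomology. What remains does not depend on $S$.

If $w$ has minimal length in $W_Mw$, then $S_w$ is a bundle of closed polydiscs over its image in $P\backslash G$. Pushing $\mc{L}_{\kappa(w,\lambda)}$ forward from such tubes gives the Banach sheaves $\mc{V}^{an}_\nu$ of \cite{BP2}, with $\lambda=d\nu$. Thus their group $H^i_{w,an}(K^p,\nu)^{+,fs}$ is the finite slope part of the summand of $H^i_w(\lambda)$ on which $T(\mbb{Z}_p)$ acts by $\nu$. Their slope bound for the ``$-$'' theory follows from Theorem \ref{thm.slopes}(1) by their duality theorem.
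\end{remark}

\begin{remark}
Formula \eqref{eq.defect} gives the defect of classicality at a minimal critical slope in terms of integers $\chi_u$ that do not depend on the weight. The same calculation applies if $\lambda+\rho$ is dominant and lies on the wall of exactly one simple root $\alpha$. If $ws_\alpha\notin\Xi$, classicality then fails already in slope zero, with defect $\chi_{ws_\alpha}$. For modular curves this is weight one, the case excluded in \cite{Howe}.
\end{remark}

\begin{remark}
Like $\Gamma_1(p^n)$, the level $K_e$ allows all nebentypus characters of bounded conductor, and our optimality statements concern their direct sum. We do not claim that ordinary classes exist for each nebentypus separately. The Steinberg classes reach only the component of the space of characters of $T(\mbb{Z}_p)$ that contains the trivial character.
\end{remark}

\begin{thebibliography}{99}

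\bibitem{Borel} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985).

\bibitem{BL} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry I, II}, Math. Ann. 295 and 296 (1993).

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).

\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem{BP1} G. Boxer and V. Pilloni, \emph{Higher Hida and Coleman theories on the modular curve}, arXiv:2002.06845.

\bibitem{BP2} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem{BP3} G. Boxer and V. Pilloni, \emph{Higher Hida theory for Siegel modular forms}, preprint.

\bibitem{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

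\bibitem{CG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).

\bibitem{Clo} L. Clozel, \emph{On limit multiplicities of discrete series representations in spaces of automorphic forms}, Invent. Math. 83 (1986).

\bibitem{Col1} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).

\bibitem{Col2} R. Coleman, \emph{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux 9 (1997).

\bibitem{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, in Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.

\bibitem{DLLZ} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem{FP} N. Fakhruddin and V. Pilloni, \emph{Hecke operators and the coherent cohomology of Shimura varieties}, arXiv:1910.03790.

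\bibitem{Ger} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem{Har1} M. Harris, \emph{Functorial properties of toroidal compactifications of locally symmetric varieties}, Proc. London Math. Soc. 59 (1989).

\bibitem{Har2} M. Harris, \emph{Automorphic forms and the cohomology of vector bundles on Shimura varieties}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem{Howe} S. Howe, \emph{Slope classicality via completed cohomology}, arXiv:2111.15576.

\bibitem{Luck} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

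\bibitem{Tem} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.

\end{thebibliography}

\end{document}
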